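\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.15in]{geometry}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\n}{{\bf n}}
\newcommand{\bk}{{\bf k}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Renormalization at critical scaling]{Renormalization of singular SPDEs at critical scaling via holomorphic functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

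\begin{document}

\begin{abstract}
We construct renormalized solutions for general systems of singular stochastic partial differential equations with critical power counting, provided the noise is damped by a sufficiently large power of a logarithm. The systems may be elliptic or parabolic, of any order, and weakly quasi-linear, and their solutions may be distributions. Examples are the $\Phi^4$ and Yang--Mills Langevin equations in four dimensions.

In this regime infinitely many terms of the perturbative expansion have the same homogeneity, so that no regularity structure is available. We show that a deterministic and local counter-term, indexed by finitely many multi-indices, nevertheless suffices. The proof makes no expansion in the noise. It conjugates the singular equation to a regular one, by an infinite composition of holomorphic maps with finite range of dependence.
\end{abstract}

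\maketitle

\tableofcontents

\section{Introduction}

In this article we prove a general renormalization theorem for singular SPDEs that are not subcritical. We allow for systems in which the nonlinearity and the linear part have the same scaling, and ask that the noise be better than critical by a power of a logarithm. Both the noise and its amplitude are kept fixed as the regularization is removed, and the limit is random.

\medskip

Our starting point is the work of Linares, Otto and Tempelmayr \cite{LOT} on the structure group of
\begin{equation}\label{ql}
(\partial_t-\Delta)u=a(u)\Delta u+\xi .
\end{equation}
They view the solutions as a manifold parameterized by the nonlinearity and a polynomial, and replace trees by multi-indices. Their structure is largely insensitive to the form of the equation, and aims at an economical description of the counter-term; for \eqref{ql} this is a single function $h(u)$, see \cite{OSSW,LOTT}. What they do need is that the solution of the linear equation has a regularity $\alpha>0$. The homogeneity of a multi-index is $\alpha$ times the number of noises plus an integer, so for $\alpha=0$ the grading collapses. The same restriction to subcritical equations underlies regularity structures in general \cite{Hairer14,BHZ,ChH,BCCH}, paracontrolled calculus \cite{GIP}, and the renormalization group approaches \cite{Kup,KM,Duch,CF}. We show that the description of the counter-term by finitely many functions of the solution survives the collapse.

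\medskip

Critical equations have so far been studied one at a time. Most results rely on an It\^o structure \cite{CSZ,DG} or on a Gaussian invariant measure \cite{CGT}. For the linear Anderson model in four dimensions, with a coupling constant that tends to zero, Gabriel and Rosati \cite{GR} analyzed the expansion term by term. Deng and Shen \cite{DS} controlled it up to order $|\log\eps|$, with a growing number of renormalization constants, as a first step towards a general theory. The recent preprint \cite{Phi44} treats a multicomponent dynamical $\Phi^4_4$ model. These works concern undamped noise and are not contained in ours. On the other hand, we are not aware of an earlier result for a general class of nonlinear equations outside of the subcritical regime.

\medskip

Several ingredients of the proof are borrowed. Treating the effective nonlinearity as a holomorphic functional, and iterating over discrete scales with help of Cauchy estimates, is due to Kupiainen \cite{Kup}. Extracting the relevant part by a Taylor expansion, and tuning it by a stable manifold argument, is standard in the renormalization group, see \cite{Duch,BBS}. The use of finite range of dependence goes back to the method described in \cite{BBS}, and shrinking domains of analyticity to KAM theory \cite{Moser}. What we add is a way to do without the terms of a perturbative expansion. Our change of variables has finite range in the noise and can be truncated locally, so that the entire effective nonlinearity may be centered at once, and then averages like a sum of independent random variables. Tuning a \emph{function} of the solution leads to a backward heat equation in that function's argument. We circumvent it by tuning each frequency at its own scale.

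\medskip

The result has limitations. The power of the logarithm is large and we make no claim on the optimal one; undamped noise is not covered. The nonlinearities are analytic, and a quasi-linear term has to be small. We construct local solutions for any amplitude, and periodic solutions for small amplitude (the setting of \cite{BOS}), but we do not treat the initial value problem with prescribed data.

\section{Motivation and interpretation of the main result}\label{S2}

\subsection{Scaling and kernels}
\mbox{}

We work on the space-time torus $\T^d=\R^d/\mathbb{Z}^d$ with a scaling $\mathfrak{s}\in\N^d$. We set
\[
D:=\sum_a\mathfrak{s}_a,\qquad |x|:=\max_a|x_a|^{1/\mathfrak{s}_a},\qquad|\n|:=\sum_a\mathfrak{s}_an_a\quad\mbox{for }\n\in\N_0^d.
\]
Balls $B(x,r)$, dilations and degrees of polynomials refer to this scaling. A \emph{kernel of order $\sigma$ and damping $\gamma$} is a function on $\T^d$ that is smooth away from the origin and satisfies, for every $\n$,
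\begin{equation}\label{kernel}
|\partial^\n K(x)|\le C_\n|x|^{\sigma-D-|\n|}\,\big|\log|x|\big|^{-\gamma}\quad\mbox{for }0<|x|\le\tfrac14 .
\end{equation}
If no damping is mentioned then $\gamma=0$. For non-integer $\alpha>0$, $C^\alpha$ denotes the closure of the smooth functions in the H\"older norm for this scaling.

\subsection{The equations and their multi-indices}
\mbox{}

The unknown $u$ has finitely many components $u_i$, each with a \emph{dimension} $\delta_i\in[0,D/2]$; one should think of $u_i$ as having regularity $-\delta_i$. We collect the $n_\circ\ge0$ components of dimension zero in $u_\circ$. A multi-index $\beta$ is a finitely supported $\N_0$-valued function on the pairs $(i,\n)$ with $\delta_i+|\n|>0$, and
\[
u^\beta:=\prod_{(i,\n)}(\partial^\n u_i)^{\beta(i,\n)},\qquad|\beta|:=\sum_{(i,\n)}\beta(i,\n)(\delta_i+|\n|).
\]
The nonlinearity has finitely many components $F_e$, of dimensions\footnote{White noise has dimension $D/2$. The restriction $s_e\le D/2$ is the usual one that excludes variance blow-up, cf.~\cite{Hairer25}.} $s_e\in(0,D/2]$:
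\begin{equation}\label{F}
F_e[u]=\sum_{|\beta|\le s_e}F_{e,\beta}(u_\circ)\,u^\beta .
\end{equation}
The coefficients $F_{e,\beta}$ are real analytic near a box, which we normalize to be $\mathsf{B}=[-1,1]^{n_\circ}$. The terms with $|\beta|=s_e$ are the critical ones. We study
\begin{equation}\label{eq}
u=G*F[u]+\lambda\Xi+f,\qquad\Xi=K*\zeta .
\end{equation}
Here $f$ is smooth and $\lambda\in[0,1]$. Each entry $G_{ie}$ is either zero or a kernel of order $s_e-\delta_i>0$. The field $\zeta$ is a vector of independent white noises, and the $i$-th row of $K$ consists of kernels of order $D/2-\delta_i$ and damping $\gamma$. Thus $\Xi_i$ has the critical regularity $-\delta_i$, improved by a logarithm.

\medskip

We call the component $i$ \emph{driving} if $G_{ie}=0$ for all $e$. Such a component is just a name for a noise, and allows for multiplicative noise in \eqref{eq}. Our only smallness assumption concerns the quasi-linear terms:
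\begin{equation}\label{small}
\sup_{\mathsf B}|F_{e,\beta}|<a_*\quad\mbox{if }u^\beta=\partial^\n u_i,\;\;|\beta|=s_e,\;\;i\mbox{ is not driving}.
\end{equation}

\subsection{Examples}\label{S2.3}
\mbox{}

Let $G$ be the Green function of $\mathcal{L}=\partial_t-\Delta+1$. In four space dimensions, $D=6$, and the equation
\[
\mathcal{L}u=-u^3+\xi
\]
has $\delta=1$ for $u$, $\delta=3$ for the driving component $\xi$, and $s=3$. The same dimensions apply to the Yang--Mills Langevin equation with DeTurck term, whose nonlinearity has the form $A\partial A+A^3$. (We do not address gauge covariance.) In two space dimensions, $D=4$, and
\begin{equation}\label{gkpz}
\mathcal{L}u=a(u)\Delta u+g(u)(\nabla u,\nabla u)+b(u)\xi
\end{equation}
has $\delta=0$ for $u$, $\delta=2$ for $\xi$, and $s=2$. Here $u$ may be vector-valued, and \eqref{small} means $|a|<a_*$. In all these cases $\xi$ is space-time white noise convolved with a kernel like $|x|^{-D}|\log|x||^{-\gamma}$. The mass in $\mathcal L$ can be removed by adding $u$ to $F$. Elliptic and fractional elliptic equations fit as well, and so do conservative ones, for which the divergence is made part of $G$.

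\medskip

Formally, each additional noise in a Picard iterate gains only a power of $|\log\eps|^{-1}$, while the expectations diverge like a power of $\eps^{-1}$. So one expects contributions to the counter-term from all orders. This does not affect the list of monomials in $u$ that it may contain, and we seek it in the form
\begin{equation}\label{h}
h^\eps_e[u]=\sum_{|\beta|<s_e}h^\eps_{e,\beta}(u_\circ)\,u^\beta .
\end{equation}
The inequality is strict, so that $h^\eps$ cannot modify the critical terms of $F$.

\subsection{Main result}
\mbox{}

Let $\eta$ be smooth, supported in $B(0,1)$ and of integral one, and set $\Xi^\eps:=\eta_\eps*\Xi$. Let $\chi_r$ be a cut-off at scale $r$ that equals one on $B(x_0,2r)$ and is supported in $B(x_0,3r)$. We call a smooth solution $\bar u$ of \eqref{eq} with $\lambda=0$ \emph{non-degenerate} if $\bar u_\circ$ has values in $\mathsf B$ and $1-G*DF[\bar u]$ is invertible on $\prod_iC^{D/2+\theta-\delta_i}$ for all small $\theta>0$. An example is $\bar u=0$ for the $\Phi^4$ equation above.

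\begin{theorem}\label{main}
Given the dimensions and $G$, there exist $a_*>0$ and $\gamma_0<\infty$ with the following property. Assume \eqref{small} and $\gamma\ge\gamma_0$. Then for every $\lambda\in[0,1]$ and every $\eta$ there are deterministic counter-terms $h^\eps$ of the form \eqref{h}, with polynomial coefficients, such that the following holds for $F^\eps:=F-h^\eps$.

\medskip

i) Let $p$ be smooth near $x_0\in\T^d$. On the event $(\lambda\Xi+p)_\circ(x_0)\in\mathsf B$ there are a random $r>0$ and random functions $u^\eps$ such that
\begin{equation}\label{eqloc}
u^\eps=G*(\chi_rF^\eps[u^\eps])+\lambda\Xi^\eps+p\quad\mbox{in }B(x_0,r),
\end{equation}
except on an event whose probability tends to zero as $\eps\downarrow0$.

\medskip

ii) Let $\bar u$ be a non-degenerate solution. There are events $\Omega_\lambda$, with $\mathbb{P}(\Omega_\lambda)\to1$ as $\lambda\downarrow0$, and random functions $u^\eps$ such that on $\Omega_\lambda$
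\begin{equation}\label{eqglob}
u^\eps=G*F^\eps[u^\eps]+\lambda\Xi^\eps+f\quad\mbox{in }\T^d,
\end{equation}
except on an event whose probability tends to zero as $\eps\downarrow0$.

\medskip

iii) In both cases, $u^\eps$ and $F^\eps[u^\eps]$ converge in probability as distributions, and $u^\eps_\circ$ converges uniformly. The limits do not depend on $\eta$.

\medskip

iv) The limit $u$ in ii) satisfies, as $\lambda\downarrow0$,
\begin{equation}\label{expansion}
(1-G*DF[\bar u])(u-\bar u)=\lambda\Xi+O(\lambda^2).
\end{equation}
This means that the remainder, tested against a smooth function and divided by $\lambda^2$, is bounded in probability on $\Omega_\lambda$.
\end{theorem}

In the examples, if $p$ is $\mathcal L$-harmonic and has no driving component, then \eqref{eqloc} implies the differential equation $\mathcal{L}u^\eps=F^\eps[u^\eps]$ in $B(x_0,r)$. So $p$ parameterizes local solutions, as the polynomial does in \cite{LOT}. Part \textit{iv)} excludes degenerate limits: the limit depends on the noise, and does so through the original nonlinearity.

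\subsection{Outline of the paper}
\mbox{}

For each scale $r_j=4^{-j}$ we seek a change of variables $u=T_j[\phi]$, with $\phi$ regular at scale $r_j$, such that
\[
F^\eps[T_j[\phi]]=F[\phi]+H_j[\phi]
\]
and $H_j$ is small. Passing to the next larger scale, we substitute $\phi+w$ for $\phi$, where $w$ solves the linear equation at scale $r_j$. As in Newton's method, this creates a term $Q_{j-1}$ that is quadratically small. The question is whether $Q_k$ stays small when it is observed at a much larger scale $r_j$.

\medskip

Section \ref{S3} introduces the spaces. Section \ref{S4} answers the question: after subtracting a local polynomial, $Q_k$ grows by at most a power of $k$. Since the sizes are $k^{-M}$ with $M$ large, squaring them more than makes up for this loss. Section \ref{S5} constructs all scales at once by a contraction, and Section \ref{S6} proves Theorem \ref{main}.

\section{The spaces of functionals}\label{S3}

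\subsection{Norms}
\mbox{}

Fix $\theta\in(0,1)$ smaller than all the positive numbers of the form $\delta_i+|\n|$ or $s_e-|\beta|$, and such that none of the H\"older exponents below is an integer. Set $m:=D/2+\theta$ and $r_j:=4^{-j}$. Let $[f]_\alpha$ be the best constant in the bound of order $\alpha$ on the Taylor remainder of $f$, and
\[
\|f\|_{\alpha,j}:=\sum_{|\n|<\alpha}r_j^{|\n|}\|\partial^\n f\|_\infty+r_j^\alpha[f]_\alpha .
\]
The usual rules for products, derivatives and analytic functions in anisotropic H\"older spaces hold for these norms, uniformly in $j$ by scaling. A test function $\psi$ is \emph{of class $(s,j)$} if it is supported in a ball of radius $r_j$ and $\|\psi\|_{s+\theta,j}\le r_j^{-D}$. For a distribution $f$ let
\[
\|f\|_{-s,j}:=r_j^s\sup\{|\langle f,\psi\rangle|\;|\;\psi\mbox{ of class }(s,j)\}.
\]
We measure fields in
\begin{align*}
\|\phi\|_{X_j}&:=\max_ir_j^{\delta_i}\|\phi_i\|_{m-\delta_i,j},\\
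\|w\|_{\dot X_k}&:=\|w\|_{X_k}+\max_{1\le j\le k}4^{\theta(k-j)}\max_i\|w_i\|_{-\delta_i,j},
\end{align*}
and nonlinearities in
\[
\|f\|_{Z_j}:=\max_er_j^{s_e}\|f_e\|_{m-s_e,j},\qquad\|f\|_{Y_j}:=\max_e\|f_e\|_{-s_e,j}.
\]
The norm of $\dot X_k$ expresses that $w$ oscillates at scale $r_k$. All spaces are complex. We write $[\phi]_j$ for $\|\phi\|_{X_j}$ with the terms $\|\phi_\circ\|_\infty$ omitted. Then
\begin{equation}\label{scal}
\|\phi\|_{X_{j+1}}\le\|\phi\|_{X_j},\qquad[\phi]_{j+1}\le4^{-\theta}[\phi]_j ,
\end{equation}
and each of the four norms at level $j$ is bounded by a constant times the same norm at level $j+1$.

\medskip

We fix an even mollifier $\varrho$, supported in the unit ball, that reproduces polynomials of degree $\le D+1$, and denote by $\varrho_k$ its version at scale $r_k$. For $j\le k$ and $\alpha\le m$,
\begin{equation}\label{moll}
\|\psi-\varrho_k*\psi\|_{\alpha,k}\lesssim(r_k/r_j)^\alpha\|\psi\|_{\alpha,j}.
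\end{equation}

Implicit constants never depend on the levels, on $\eps$ or on $\lambda$. Constants denoted by $C_*$ depend only on the dimensions, $\theta$ and $G$. The symbol $o(1)$ refers to $j\to\infty$ and may depend on $F$. Unless stated otherwise, levels are at least $j_0$, a large number that depends on $G$ and $F$, but not on $K$, $\eta$ or $\lambda$.

\subsection{Decomposition of the kernel and of the noise}
\mbox{}

\begin{lemma}\label{lemG}
There is a decomposition $G=\sum_{k\ge0}G_k$ into smooth kernels, with $G_k$ supported in $B(0,r_k)$ for $k\ge1$, such that $G_{\ge k}:=\sum_{l\ge k}G_l$ and $G_{<k}:=G-G_{\ge k}$ satisfy
\begin{gather}
\|G_k*f\|_{\dot X_k}\le C_*\|f\|_{Y_k},\qquad\|G_{\ge k}*f\|_{\dot X_k}\le C_*\|f\|_{Z_k},\label{G1}\\
|\partial^\n(G_{<k})_{ie}|\le C_{*,\n}\,r_k^{s_e-\delta_i-D-|\n|}.\label{G2}
\end{gather}
\end{lemma}

\begin{proof}
Consider an entry of order $\sigma=s_e-\delta_i$, and split it by a partition of unity into pieces $G'_k$ that live at distance $\sim r_k$ from the origin. As in \cite[Lemma 5.5]{Hairer14} we correct the moments. Let $\Theta_k$ be a combination of fixed bump functions at scale $r_k$ that has the same moments of degree $\le D+1$ as $\sum_{l\ge k}G'_l$. Set $G_k:=G'_k+\Theta_{k+1}-\Theta_k$ for $k\ge1$, and let $G_0$ be the rest. Since $\sigma>0$ we have $|\partial^\n G_k|\lesssim r_k^{\sigma-D-|\n|}$, which gives \eqref{G2} as $\sigma<D$. Moreover $G_k$ annihilates polynomials of degree $\le D+1$.

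The $X_k$-part of the first bound in \eqref{G1} is immediate. The $X_k$-part of the second one is the Schauder estimate: rescaled to $r_k=1$, the Fourier transform of $G_{\ge k}$ is a symbol of order $-\sigma$, uniformly in $k$.

Now let $\psi$ be of class $(\delta_i,j)$, $j\le k\le l$, and $\check G_l:=G_l(-\cdot)$. By the vanishing moments, $\check G_l*\psi$ and its derivatives at scale $r_l$ are $\lesssim r_j^{-D}r_l^\sigma(r_l/r_j)^{\delta_i+\theta}$. For $l=k$ we cut this function into $\lesssim(r_j/r_k)^D$ pieces at scale $r_k$ and get
\[
|\langle G_k*f_e,\psi\rangle|\lesssim r_j^{-\delta_i}(r_k/r_j)^\theta\|f_e\|_{-s_e,k}.
\]
For $G_{\ge k}$ we use $\|f_e\|_\infty\le r_k^{-s_e}\|f\|_{Z_k}$ instead, and sum over $l\ge k$.
\end{proof}

For $\eps>0$ define $N=N(\eps)$ by $r_{N+1}<\eps\le r_N$. We include the unregularized noise as the case $\eps=0$, $N=\infty$.

\begin{lemma}\label{lemXi}
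We have $\lambda\Xi^\eps=\sum_{0\le k\le N}\Xi_k^\eps$ with smooth centered fields $\Xi^\eps_k$, which are convolutions of $\zeta$ with kernels supported, for $k\ge1$, in $B(0,2r_k)$. For fixed $k$, $\Xi_k^\eps\to\Xi_k^0$ smoothly. Setting $\Xi^\eps_k:=0$ for $k>N$, we have for $k\ge j_0$
\begin{equation}\label{Xi}
\big\|\|\Xi_k^\eps\|_{X_k}\big\|_{L^k(\Omega)}\lesssim\lambda k^{\frac32-\gamma},\qquad
\big\|\|\Xi_k^\eps-\Xi^0_k\|_{X_k}\big\|_{L^k(\Omega)}\lesssim N^{-1}k^{\frac52-\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
Split $K=\sum_{k\ge0}K_k$ by a partition of unity, with $K_k$ supported in $r_{k+2}\le|x|\le r_k$ for $k\ge1$. Use the kernels $\lambda\eta_\eps*K_k$ for $k<N$, and $\lambda\eta_\eps*\sum_{l\ge N}K_l$ for $k=N$. In the $i$-th row we have $\|K_l\|_{L^1}\lesssim r_l^{D/2-\delta_i}l^{-\gamma}$. Hence the $\n$-th derivative of any of these kernels is $\lesssim\lambda k^{1-\gamma}r_k^{-D/2-\delta_i-|\n|}$. So the $i$-th component of $\partial^\n\Xi^\eps_k(x)$ is Gaussian with standard deviation $\lesssim\lambda k^{1-\gamma}r_k^{-\delta_i-|\n|}$, and its $L^k(\Omega)$-norm is at most $\sqrt k$ times larger. The Sobolev embedding at scale $r_k$ with exponent $k$ costs a factor $r_k^{-D/k}=4^D$. This proves the first bound. For the difference we gain a factor $\eps/r_k\le k/N$ if $k<N$, and use $1\le k/N$ otherwise.
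\end{proof}

\subsection{Domains and functionals}
\mbox{}

Let $V(y):=\{\cos z\,|\,|\mathrm{Im}\,z|<y\}^{n_\circ}$, a product of ellipses around $\mathsf B$. Fix $y_*>0$ such that the $F_{e,\beta}$ are holomorphic and bounded on $V(2y_*)$, and satisfy \eqref{small} there. Set
\[
V_j:=V(y_*-\tfrac1j),\qquad\kappa_j:=j^{-3},\qquad\cD_j:=\{\phi\in X_j\,|\,\phi_\circ(\T^d)\subset V_j,\;[\phi]_j<\kappa_j\}.
\]
The sets $\cD_j$ are open and convex. The distance from $V_j$ to the complement of $V_{j+1}$ is $\gtrsim j^{-2}\gg\kappa_j$. Together with \eqref{scal} this gives a constant $c>0$ such that
\begin{equation}\label{room}
\phi\in\cD_j,\quad\|w\|_{X_{j+1}}<c\kappa_{j+1}\quad\Longrightarrow\quad\phi+w\in\cD_{j+1}.
\end{equation}
By the Cauchy estimate, a holomorphic map on $\cD_{j+1}$ that is bounded by $M$ is thus Lipschitz with constant $\lesssim M/\kappa_{j+1}$ on the $\frac c2\kappa_{j+1}$-neighborhood of $\cD_j$.

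\medskip

A \emph{functional} is a random, bounded and holomorphic map $Q$ on $\cD_j$ that sends real fields to real ones, and is covariant: translating $\phi$ and $\zeta$ translates $Q[\phi]$. It has \emph{range} $R$ if for every open set $U$, the restriction $Q[\phi]|_U$ depends only on the restrictions of $\phi$ and of $\zeta$ to $U+B(0,R)$.

\begin{definition}
A \emph{force of level $j$} is a functional $\cD_j\to Y_j$ of range $5r_j$. A \emph{corrector of level $j$} is a functional $\cD_j\to\dot X_j$ of range $8r_j$ whose driving components vanish. In either case we write\footnote{The supremum is measurable, since $X_j$ is separable.}
\[
|Q|_j:=\sup_{\phi\in\cD_j}\|Q[\phi]\|,\qquad\tn{Q}_j:=\big\||Q|_j\big\|_{L^j(\Omega)}.
\]
\end{definition}

The moment grows with the level. This will make the supremum over the torus affordable, and causes no harm because randomness is only passed on from small to large scales.

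\begin{lemma}\label{lemDF}
On $\cD_j$, the first two derivatives of $F\colon X_j\to Z_j$ are $\lesssim1$. If $\phi\in\cD_j$, $k\ge j$, and the driving components of $w$ vanish, then
\begin{align}
\|DF[\phi]w\|_{Z_j}&\le(C_*a_*+o(1))\|w\|_{X_j},\label{DF1}\\
\|DF[\phi]w\|_{Y_j}&\le(C_*a_*+o(1))\,4^{-\theta(k-j)}\|w\|_{\dot X_k}.\label{DF2}
\end{align}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{F} and the product rule. Write $DF_e[\phi]w=\sum c_{i,\n}\partial^\n w_i$. Then $c_{i,\n}$ is a sum of terms $g(\phi_\circ)\phi^{\beta'}$ with $|\beta'|\le s_e-\delta_i-|\n|$. Such a term lies in $C^{m-s_e+\delta_i+|\n|}$, with norm $\lesssim r_j^{\delta_i+|\n|-s_e}$ at level $j$. It carries an additional factor $r_j^\theta$ if the inequality for $|\beta'|$ is strict, and a factor $\kappa_j$ if $\beta'\ne0$. In the remaining case it is one of the coefficients in \eqref{small}, whose norm is at most $a_*+O(\kappa_j)$. This gives \eqref{DF1}.

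If $\psi$ is of class $(s_e,j)$, then, because of $m-s_e\ge\theta$, the function $r_j^{s_e-\delta_i}\partial^\n(c_{i,\n}\psi)$ is $C_*a_*+o(1)$ times a function of class $(\delta_i,j)$. Now \eqref{DF2} follows from an integration by parts and the definition of $\dot X_k$.
\end{proof}

\subsection{Truncation}
\mbox{}

Fluctuations are unbounded, so we have to truncate them. It is essential to do so locally.

\begin{lemma}\label{lemtr}
Given $\mu>0$, to every force $H$ of level $j$ one may associate a functional $\tilde H$ of range $7r_j$ such that $\tilde H=H$ if $|H|_j\le\mu$, and
\[
|\tilde H|_j\le C_*\min\{\mu,|H|_j\},\qquad|\tilde H-\tilde H'|_j\le C_*|H-H'|_j .
\]
The same holds for $\Xi^\eps_j$ in the norm of $X_j$, with range $4r_j$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, supported in the unit ball and of integral one, and let $\chi_y$ be its dilate to $B(y,r_j)$, so that $r_j^{-D}\int\chi_y\,dy=1$. We have $|\chi_yH|_j\le C_1|H|_j$. Let $\mathcal R$ be the radial retraction onto the ball of radius $C_1\mu$ for the norm $|\cdot|_j$; it is $2$-Lipschitz. Set $\tilde H:=r_j^{-D}\int\mathcal R(\chi_yH)\,dy$. The retraction multiplies by a scalar that does not depend on $\phi$, and depends on $\zeta$ only in $B(y,6r_j)$. The bounds follow since a ball of radius $r_j$ sees only a set of $y$'s of volume $\lesssim r_j^D$. The proof for $\Xi_j^\eps$ is the same.
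\end{proof}

\section{The counter-term}\label{S4}

\subsection{Localization and averaging}
\mbox{}

The following lemma takes the place of the stochastic estimates on a model. Set $\ell_1:=\frac{3D}{2\theta}+2$.

\begin{lemma}\label{lemloc}
To a force $Q$ of level $k$ one may associate a deterministic expression
\[
(\loc Q)_e[\phi]=\sum_{|\beta|<s_e}q_{e,\beta}(\phi_\circ)\phi^\beta ,
\]
which depends linearly on $\E Q$. Its coefficients are holomorphic on $V_{k-1}$, real on $\mathsf B$, and satisfy
\begin{equation}\label{loc1}
|q_{e,\beta}|\lesssim k^{\ell_1}r_k^{|\beta|-s_e}\,\E|Q|_k .
\end{equation}
Moreover, for $j\le k-3$ and $q\in[k/2,k]$,
\begin{equation}\label{loc2}
\big\||Q-\loc Q|_j\big\|_{L^q(\Omega)}\lesssim k^{\ell_1}\big\||Q|_k\big\|_{L^q(\Omega)}.
\end{equation}
\end{lemma}

\begin{proof}
We fix the component $e$ and drop it from the notation. Write $s=s_e$, $M=|Q|_k$ and $\tau=r_k/r_j$. Let $\phi\in\cD_j$ and let $\psi$ be of class $(s,j)$, supported in $B(x_0,r_j)$.

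\medskip

{\sc Step 1}. Mollification. The functional $\bar Q:=\varrho_k*Q$ is defined pointwise, has range $6r_k$, and $|\bar Q|\lesssim r_k^{-s}M$. By \eqref{moll} and a partition of unity at scale $r_k$,
\[
|\langle Q[\phi]-\bar Q[\phi],\psi\rangle|\lesssim r_k^{-s}\tau^{s+\theta}M\le r_j^{-s}M .
\]

{\sc Step 2}. Taylor expansion. Let $\chi_x$ be a cut-off at scale $r_k$ that equals one on $B(x,7r_k)$. For $v\in V_{k-1}$, and numbers $\mathsf z_{i,\n}$ indexed by the pairs with $0<\delta_i+|\n|<s$, consider the field $\phi_{x,v,\mathsf z}$ that is obtained by adding
\[
\chi_x\sum_\n\mathsf z_{i,\n}\frac{(\cdot-x)^\n}{\n!}
\]
to the $i$-th component of the constant $v$. (We extend $v$ by zero in the components of positive dimension.) If $c$ is small and $|\mathsf z_{i,\n}|<c\kappa_kr_k^{-\delta_i-|\n|}$, this field lies in $\cD_k$, at distance at least $c\kappa_k$ from the boundary. We expand
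\[
\bar Q[\phi_{x,v,\mathsf z}](x)=\sum_\beta A_\beta(x,v)\,\mathsf z^\beta .
\]
Put $\Lambda:=C\kappa_k^{-1/\theta}$ with $C$ large. Every variable has dimension at least $\theta$, so the Cauchy estimate gives
\begin{equation}\label{Ab}
|A_\beta(x,v)|\lesssim(\Lambda/2)^{|\beta|}r_k^{|\beta|-s}M,
\end{equation}
uniformly in $\beta$. We claim that
\begin{equation}\label{tay}
\Big|\bar Q[\phi](x)-\sum_{|\beta|<s}A_\beta(x,\phi_\circ(x))\phi^\beta(x)\Big|\lesssim r_k^{-s}(\Lambda\tau)^sM=\Lambda^sr_j^{-s}M .
\end{equation}
Since $|\phi^\beta|\le r_j^{-|\beta|}$, each term on the l.~h.~s.~satisfies this bound if $\Lambda\tau>1$. If $\Lambda\tau\le1$, take $v=\phi_\circ(x)$ and $\mathsf z_{i,\n}=\partial^\n\phi_i(x)$, which is admissible. By locality we may replace $\phi$ by $v+\chi_x(\phi-v)$. By Taylor's formula and $m\ge s$, this differs from $\phi_{x,v,\mathsf z}$ by $O(\tau^s)$ in $X_k$. By the choice of $\Lambda$, the difference is at most $\frac c2\kappa_k(\Lambda\tau)^s$. So the Cauchy estimate allows to pass to $\phi_{x,v,\mathsf z}$, with an error as in \eqref{tay}. By \eqref{Ab}, the terms with $|\beta|\ge s$ are bounded in the same way.

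\medskip

{\sc Step 3}. Averaging. By covariance, $q_\beta(v):=\E A_\beta(x,v)$ does not depend on $x$. This defines $\loc Q$, and \eqref{loc1} follows from \eqref{Ab} and $\Lambda^s\lesssim k^{3D/(2\theta)}$.

Fix $\beta$ with $g:=s-|\beta|>0$. For each $v$, the field $Z:=A_\beta-q_\beta$ is stationary and centered, and $Z(x,v)$ depends on $\zeta$ in $B(x,6r_k)$. By Lemma \ref{lemMZ}, \eqref{Ab} and $g\le D/2$, we have for $j\le l\le k$
\[
\|\varrho_l*Z(x,v)\|_{L^q(\Omega)}\lesssim\sqrt k\,(r_k/r_l)^{D/2}\Lambda^sr_k^{-g}\|M\|_{L^q(\Omega)}\le\sqrt k\,\Lambda^sr_l^{-g}\|M\|_{L^q(\Omega)}.
\]
Hence, with norms in $L^q(\T^d\times V_{j+2})$, the random variable
\[
\Theta:=r_k^g\|Z\|+\sum_{l=j}^kr_l^g\|\varrho_l*Z\|
\]
satisfies $\|\Theta\|_{L^q(\Omega)}\lesssim k^{\ell_1}\|M\|_{L^q(\Omega)}$. By the mean value property in $v$, the norms in $L^q(\T^d)$ at any fixed $v\in V_{j+1}$ are bounded by the norms just used, times $(Cj^{4n_\circ})^{1/q}\lesssim1$.

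Let $\omega$ be of class $(g,j)$. In the identity
\[
\delta=\varrho_j*\varrho_j+\sum_{l=j}^{k-1}(\varrho_{l+1}+\varrho_l)*(\varrho_{l+1}-\varrho_l)+(\delta+\varrho_k)*(\delta-\varrho_k)
\]
we put the first factor of each term on $Z$ and the second on $\omega$. By \eqref{moll}, the second factor at scale $r_l$ has $L^{q'}$-norm $\lesssim(r_l/r_j)^gr_j^{-D/q}$, where $q'$ is the dual exponent. Since $q\ge j/2$, we have $r_j^{-D/q}\le16^D$. H\"older's inequality yields
\begin{equation}\label{pair}
|\langle Z(\cdot,v),\omega\rangle|\lesssim r_j^{-g}\Theta\quad\mbox{for all }v\in V_{j+1}.
\end{equation}

{\sc Step 4}. Freezing the argument. Let $v^0:=\phi_\circ(x_0)$. On $B(x_0,r_j)$ we have $|\phi_\circ-v^0|\lesssim\kappa_j\ll j^{-2}$. By Cauchy's formula, $Z(x,\phi_\circ(x))$ is thus the average of
\[
Z(x,v)\,\Pi_v(x),\qquad\Pi_v(x):=\prod_{a=1}^{n_\circ}\frac{v_a-v^0_a}{v_a-\phi_{\circ,a}(x)},
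\]
over $v$ in a product of circles of radius $\sim j^{-2}$ around $v^0$, which lies in $V_{j+1}$. On this ball, $\Pi_v$ has norm $\lesssim1$ in $C^m$ at level $j$. Moreover $\phi^\beta\in C^{m-|\beta|}$ and $m-|\beta|\ge g+\theta$. So $r_j^{|\beta|}\psi\phi^\beta\Pi_v$ is of class $(g,j)$, up to a constant. By \eqref{pair},
\[
|\langle Z(\cdot,\phi_\circ)\phi^\beta,\psi\rangle|\lesssim r_j^{-s}\Theta ,
\]
uniformly in $\phi$ and $\psi$. Together with Step 1 and \eqref{tay} this proves \eqref{loc2}.
\end{proof}

\subsection{Tuning a function}
\mbox{}

We cannot use $\loc Q$ itself as a counter-term. A counter-term is present at all scales, but the coefficients of $\loc Q$ live on $V_{k-1}$, while smaller scales require larger domains. We therefore subtract only the low frequencies in $v$. The high ones need no tuning, because shrinking the domain damps them faster than scaling amplifies them.

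\medskip

A bounded holomorphic function $q$ on $V(y)$ has an expansion $q=\sum_{\bk\in\N_0^{n_\circ}}q_\bk T_\bk$ in products of Chebyshev polynomials, which is the Fourier series of $q(\cos z)$. With $|\bk|:=\sum_ak_a$ we have
\[
|q_\bk|\le2^{n_\circ}e^{-y|\bk|}\sup|q|,\qquad|T_\bk|\le e^{y'|\bk|}\quad\mbox{on }V(y').
\]
For $g>0$ let $P_n^gq$ be the part of the series with $|\bk|\le k_n:=gn^2\log4$.

\begin{lemma}\label{lemsplit}
If $q$ is holomorphic and $|q|\le r_n^{-g}$ on $V_n$, then on $V_j$
\begin{align*}
|q-P^g_nq|&\lesssim n^{2n_\circ}r_j^{-g}&&\mbox{for }j<n,\\
|P^g_nq|&\lesssim n^{2n_\circ}4^{-g(j-n)^2/j}\,r_j^{-g}&&\mbox{for }j\ge n .
\end{align*}
\end{lemma}

\begin{proof}
On $V_j$ we have $|q_\bk T_\bk|\lesssim r_n^{-g}\exp(|\bk|\frac{j-n}{jn})$. For $j<n$ and $|\bk|>k_n$ this is at most
\[
r_n^{-g}\exp\big(-|\bk|\tfrac{n-j}{n^2}\big)\le r_j^{-g}\exp\big(-\tfrac{|\bk|-k_n}{n^2}\big),
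\]
and we sum over $\bk$. For $j\ge n$ there are $\lesssim n^{2n_\circ}$ terms with $|\bk|\le k_n$, each of size $\lesssim r_n^{-g}4^{gn(j-n)/j}=r_j^{-g}4^{-g(j-n)^2/j}$.
\end{proof}

\subsection{Summing over the scales}
\mbox{}

We now fix the remaining parameters:
\[
\ell:=\ell_1+2n_\circ,\qquad\mu_j:=j^{-\ell-6},\qquad\nu_j:=j^4\mu_j^2,\qquad\gamma_0:=2\ell+11 .
\]
They are made such that
\begin{equation}\label{par}
j^{\ell+1}\nu_j=\frac{\mu_j}j,\qquad\frac{\mu_j^2}{\kappa_j}=\frac{\nu_j}j,\qquad j^{\frac52-\gamma}\le\nu_j .
\end{equation}
Given forces $Q_k$ of level $k\ge j_0$, let $h_k$ be obtained from $\loc Q_k$ by applying $P^{s_e-|\beta|}_{k-1}$ to the coefficient $q_{e,\beta}$. It is of the form \eqref{h} with polynomial coefficients. Set
\begin{equation}\label{S}
h_{<j}:=\sum_{j_0\le k<j}h_k,\qquad S_j:=\sum_{k\ge j}(Q_k-h_k)-h_{<j}.
\end{equation}
These depend linearly on the sequence $(Q_k)_k$, and $S_j=S_{j+1}+Q_j$.

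\begin{proposition}\label{propS}
Let $\vartheta\in\{\frac12,1\}$ and assume $\||Q_k|_k\|_{L^{\vartheta k}(\Omega)}\le A\nu_k$ for all $k$. Then $S_j$ is a force of level $j$, and
\[
\big\||S_j|_j\big\|_{L^{\vartheta j}(\Omega)}+\sup_{\phi\in\cD_j}\|h_{<j}[\phi]\|_{Z_j}\lesssim A\,\frac{\mu_j}j .
\]
\end{proposition}

\begin{proof}
For $k\ge j+3$, we write $Q_k-h_k=(Q_k-\loc Q_k)+(\loc Q_k-h_k)$. By \eqref{loc2}, \eqref{loc1} and the first bound of Lemma \ref{lemsplit}, it contributes $\lesssim Ak^\ell\nu_k$. For $j\le k\le j+2$ the same bound holds for $Q_k$ and $h_k$ separately, by the second bound of Lemma \ref{lemsplit}. The sum over $k\ge j$ is $\lesssim Aj^{\ell+1}\nu_j$.

By the second bound again, on $V_{j+1}$ the coefficient of $\phi^\beta$ in the $e$-th component of $h_{<j}$ is
\[
\lesssim Ar_j^{|\beta|-s_e}\sum_{k<j}k^\ell\nu_k4^{-\theta(j-k)^2/j}\lesssim Ar_j^{|\beta|-s_e}j^{\ell+1}\nu_j ;
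\]
the terms with $k<j/2$ are exponentially small in $j$. Since $[\phi]_j$ is much smaller than the margin between $V_j$ and $V_{j+1}$, composing with $\phi_\circ$ and multiplying by $\phi^\beta$ gives the bound in $Z_j$, and thus in $Y_j$. We conclude by \eqref{par}.
\end{proof}

\section{The change of variables}\label{S5}

\subsection{A fixed point problem for all scales}
\mbox{}

Let $C_0$ be twice the product of the constants in \eqref{G1} and Lemma \ref{lemtr}. Let $\mathfrak X$ be the set of sequences $X=(Q_j,W_j)_{j\ge j_0}$ of forces $Q_j$ and correctors $W_j$ of level $j$ such that, almost surely,
\[
|Q_j|_j\le\nu_j,\qquad|W_j|_j\le C_0\mu_j .
\]
It is complete for the metric
\[
\dist(X,X'):=\sup_j\max\Big\{\frac{\tn{Q_j-Q_j'}_j}{\nu_j},\frac{\tn{W_j-W_j'}_j}{\mu_j}\Big\}.
\]
Fix $\eps\ge0$ with $N>j_0$, and write $\Xi_k=\Xi_k^\eps$. Given $X\in\mathfrak X$, define $S_j$ by \eqref{S} and
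\begin{equation}\label{H}
H_j[\phi]:=S_j[\phi]+\sum_{k>j}DF[\phi]\big(W_k[\phi]+\Xi_k\big).
\end{equation}
Let $\tilde H_j$ be the truncation of $H_j$ at size $\mu_j$, and $\tilde\Xi_j$ the truncation of $\Xi_j$ at size $\kappa_j\mu_j$. For $j<N$, $k:=j+1$ and $\phi\in\cD_j$, put $w:=W_k[\phi]+\tilde\Xi_k$ and
\begin{align}
\hat Q_j[\phi]&:=F[\phi+w]-F[\phi]-DF[\phi]w+\tilde H_k[\phi+w]-\tilde H_k[\phi],\label{Qhat}\\
\hat W_j[\phi]&:=G_j*\tilde H_j[\phi]+G_{\ge k}*(F[\phi+w]-F[\phi])+W_k[\phi+w]-W_k[\phi].\label{What}
\end{align}
This makes sense by \eqref{room}, since $\|w\|_{X_k}\lesssim\mu_k\ll\kappa_k$. If $N$ is finite we complete the definition by
\begin{equation}\label{top}
\hat W_N:=-G_{\ge N}*h_{<N},\qquad\hat Q_j:=0\;\;\mbox{for }j\ge N,\qquad\hat W_j:=0\;\;\mbox{for }j>N .
\end{equation}
We write $\mathcal M^\eps X:=(\hat Q_j,\hat W_j)_j$.

\begin{proposition}\label{propfix}
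If $a_*$ is small and $j_0$ is large, then $\mathcal M^\eps$ has a unique fixed point $X^\eps$ in $\mathfrak X$. The associated functionals satisfy
\begin{align}
\tn{H_j^\eps}_j+\tn{W_j^\eps}_j&\lesssim\lambda\mu_j,\label{f1}\\
\tn{H_j^0}_j+\tn{W_j^0}_j&\lesssim\mu_j/j,\label{f2}\\
\tn{H_j^\eps-H_j^0}_j+\tn{W_j^\eps-W_j^0}_j&\lesssim\mu_j/N,\label{f3}\\
\big\||S_j^0|_j\big\|_{L^{j/2}(\Omega)}&\lesssim\lambda^2\mu_j .\label{f4}
\end{align}
\end{proposition}

\begin{proof}
{\sc Step 1}. The linear part. Consider $X,X'\in\mathfrak X$ and two noises $(\Xi_k)_k$, $(\Xi'_k)_k$, and set
\[
\mathfrak n:=\sup_k\nu_k^{-1}\big\|\|\Xi_k-\Xi'_k\|_{X_k}\big\|_{L^k(\Omega)},\qquad\omega_j:=\sup_{k\ge j}\mu_k^{-1}\tn{W_k-W'_k}_k .
\]
The functional $DF[\phi]\Xi_k$ is a force of level $k-1$ with vanishing expectation, so its localization vanishes. Proposition \ref{propS} thus controls both $S_j$ and the sum over $DF[\phi]\Xi_k$ in \eqref{H}. For the sum over $DF[\phi]W_k[\phi]$ we use \eqref{DF2}. This shows that $H_j$ is a force of level $j$, and that
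\begin{equation}\label{Hlip}
\tn{H_j-H_j'}_j\le(C_*a_*+o(1))\,\omega_j\mu_j+C\frac{\mu_j}j\big(\dist(X,X')+\mathfrak n\big).
\end{equation}

{\sc Step 2}. The nonlinear part. The map $\hat Q_j$ has range at most $7r_k+8r_k\le5r_j$, and $\hat W_j$ has range at most $\max\{8r_j,16r_k\}=8r_j$. Covariance, holomorphy and realness are preserved, and the driving components of $\hat W_j$ vanish.

Let $b_k:=|\tilde H_k|_k+|W_k|_k+\|\tilde\Xi_k\|_{X_k}$, so that $b_k\lesssim\mu_k$. By Lemma \ref{lemDF} and the Cauchy estimate,
\begin{equation}\label{quad}
|\hat Q_j|_j\lesssim b_k^2/\kappa_k\lesssim\nu_j/j .
\end{equation}
The same bound holds for the last difference in \eqref{What}, and for what remains of the middle term after subtracting $G_{\ge k}*DF[\phi]w$. These expressions are holomorphic in $(\tilde H_k,W_k,\tilde\Xi_k)$, and the bound persists on a ball of twice the size. So their Lipschitz constant in these variables is $\lesssim\mu_k/\kappa_k$. By \eqref{G1} and Lemma \ref{lemDF},
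\[
|G_{\ge k}*DF[\phi]w|_j\le(C_*a_*+o(1))|W_k|_k+C\|\tilde\Xi_k\|_{X_k},
\]
and likewise for differences. Finally, $|G_j*\tilde H_j|_j\le\frac12C_0\mu_j$ by the choice of $C_0$. At the top level \eqref{top}, Proposition \ref{propS} and \eqref{G1} give
\begin{equation}\label{topb}
|\hat W_N|_N\lesssim\frac{\mu_N}N,\qquad|\hat W_N-\hat W'_N|_N\lesssim\frac{\mu_N}N\dist(X,X').
\end{equation}
Hence $\mathcal M^\eps$ maps $\mathfrak X$ into itself if $a_*$ is small and $j_0$ is large. Combining the Lipschitz bounds with Lemma \ref{lemtr} and \eqref{Hlip}, we get for $j<N$, after adjusting $a_*$ and $j_0$,
\begin{equation}\label{lip}
\frac{\tn{\hat Q_j-\hat Q_j'}_j}{\nu_j}+\frac{\tn{\hat W_j-\hat W'_j}_j}{\mu_j}\le\frac14\,\omega_j+\frac Cj\big(\dist(X,X')+\mathfrak n\big).
\end{equation}
Here we used that the $L^j(\Omega)$-norm is bounded by the $L^k(\Omega)$-norm. For $j_0$ large, \eqref{topb} and \eqref{lip} with $\mathfrak n=0$ show that $\mathcal M^\eps$ is a contraction with constant $\frac12$. The choice of $a_*$ involved only constants of type $C_*$, and that of $j_0$ did not involve the noise.

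\medskip

{\sc Step 3}. Dependence on the noise. For zero noise the fixed point is $X'=0$. Comparing with it we have $\mathfrak n\lesssim\lambda$ by \eqref{Xi} and \eqref{par}. So $\dist(X^\eps,0)\lesssim\lambda$, and \eqref{f1} follows from \eqref{Hlip}. For $\eps=0$, taking the supremum of \eqref{lip} over the levels $\ge j$ gives $\omega_j\le\frac14\omega_j+C/j$. With \eqref{Hlip} this proves \eqref{f2}.

Next we have $\dist(X^\eps,X^0)\le2\dist(\mathcal M^\eps X^0,\mathcal M^0X^0)$. The levels $j<N$ contribute $\lesssim1/N$ to the r.~h.~s., by \eqref{lip} and \eqref{Xi}. The levels $j\ge N$ contribute $\lesssim1/N$ by \eqref{quad}, \eqref{f2} and \eqref{topb}. With \eqref{Hlip} this proves \eqref{f3}.

Finally, by \eqref{f1} we have $\|b_k\|_{L^k(\Omega)}\lesssim\lambda\mu_k$. So \eqref{quad} gives $\||Q_j^0|_j\|_{L^{j/2}(\Omega)}\lesssim\lambda^2\nu_j$, and \eqref{f4} follows from Proposition \ref{propS} with $\vartheta=\frac12$.
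\end{proof}

For $\eps>0$, the counter-term of Theorem \ref{main} is
\[
h^\eps:=h_{<N}\quad\mbox{for the fixed point }X^\eps .
\]

\subsection{The conjugation}
\mbox{}

Where the truncations are inactive, the fixed point transforms the equation exactly. For $\phi\in\cD_J$ define
\begin{equation}\label{chain}
\phi_J:=\phi,\qquad\phi_k:=\phi_{k-1}+W^\eps_k[\phi_{k-1}]+\Xi^\eps_k\quad\mbox{for }k>J .
\end{equation}

\begin{proposition}\label{propconj}
Let $\eps>0$ and $J\le N$. Consider the event that
\begin{equation}\label{good}
|H^\eps_k|_k\le\mu_k\quad\mbox{and}\quad\|\Xi^\eps_k\|_{X_k}\le\kappa_k\mu_k\quad\mbox{for all }k\ge J .
\end{equation}
On this event, for every $\phi\in\cD_J$, we have $\phi_k\in\cD_k$ for all $k$, and $u=T^\eps_J[\phi]:=\phi_N$ satisfies
\begin{align}
F^\eps[u]&=F[\phi]+H^\eps_J[\phi],\label{c1}\\
u-G_{\ge J}*F^\eps[u]-\Xi^\eps_{>J}&=\phi-G_{\ge J}*F[\phi]-W^\eps_J[\phi].\label{c2}
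\end{align}
\end{proposition}

\begin{proof}
We drop $\eps$ from $H$, $W$ and $\Xi$. By \eqref{good} all tildes may be omitted, and $\phi_k\in\cD_k$ by \eqref{room}. We argue by downward induction in the level. At level $N$ we have $u=\phi$, $H_N=-h^\eps$ and $W_N=-G_{\ge N}*h^\eps$, so that both identities hold.

Assume them at level $k=j+1$. Let $\phi\in\cD_j$, $w=W_k[\phi]+\Xi_k$ and $\phi'=\phi+w$, so that $u=T_j^\eps[\phi]=T_k^\eps[\phi']$. By \eqref{H} and \eqref{Qhat},
\[
H_j[\phi]=H_k[\phi]+Q_j[\phi]+DF[\phi]w=H_k[\phi']+F[\phi']-F[\phi],
\]
which gives \eqref{c1} at level $j$. Using it, and \eqref{c2} at level $k$, the l.~h.~s.~of \eqref{c2} at level $j$ equals
\[
\phi'-G_{\ge k}*F[\phi']-W_k[\phi']-G_j*(F[\phi]+H_j[\phi])-\Xi_k .
\]
Inserting $\phi'-\Xi_k=\phi+W_k[\phi]$ and \eqref{What}, this is $\phi-G_{\ge j}*F[\phi]-W_j[\phi]$.
\end{proof}

\section{The solutions}\label{S6}

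\subsection{Passing to the limit}\label{S6.1}
\mbox{}

Let $\mathcal G_J$ be the event that \eqref{good} holds for $\eps=0$ with both r.~h.~s.~halved. By \eqref{f2}, \eqref{Xi} and Markov's inequality, the condition at level $k$ fails with probability $\lesssim(C/k)^k$. So almost surely $\mathcal G_J$ holds for all large $J$. In the same way, by \eqref{f3} and \eqref{Xi},
\begin{equation}\label{conv}
\sup_{k\ge j_0}\Big(\frac{|H_k^\eps-H_k^0|_k+|W_k^\eps-W_k^0|_k}{\mu_k}+\frac{\|\Xi_k^\eps-\Xi_k^0\|_{X_k}}{\nu_k}\Big)\to0\quad\mbox{in probability},
\end{equation}
since the supremum exceeds $t$ with probability at most $\sum_{k\ge j_0}(C/(Nt))^k$. In particular, on $\mathcal G_J$ the condition \eqref{good} holds except on an event of vanishing probability as $\eps\downarrow0$.

\medskip

Suppose that on $\mathcal G_J$ we are given $\phi^\eps\in\cD_J$ that converge in $X_J$, in probability, to $\phi^0\in\cD_J$. By \eqref{chain},
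\begin{equation}\label{series}
u^\eps:=T_J^\eps[\phi^\eps]=\phi^\eps+\Xi^\eps_{>J}+\sum_{k>J}W^\eps_k[\phi^\eps_{k-1}].
\end{equation}
By \eqref{conv} and induction in $k$, each term of the series converges. The $i$-th component of the $k$-th term is at most $C_04^{-\theta(k-J)}\mu_k$ in the norm $\|\cdot\|_{-\delta_i,J}$. If $\delta_i=0$ it is at most $C_0\mu_k$ in the supremum norm. Both bounds are summable. The noise $\Xi^\eps_{>J}$ converges as a distribution, and uniformly in the components of dimension zero. Hence $u^\eps$ converges, in the sense of part \textit{iii)}, to the expression \eqref{series} for $\eps=0$. By \eqref{c1}, $F^\eps[u^\eps]$ converges in $Y_J$ to $F[\phi^0]+H_J^0[\phi^0]$.

The objects with $\eps=0$ do not involve $\eta$. So for parts \textit{i)} to \textit{iii)} it remains to find suitable $\phi^\eps$, with $J$ and $\phi^0$ independent of $\eta$.

\subsection{Local solutions}
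\mbox{}

Let $v:=(\lambda\Xi+p)_\circ(x_0)\in\mathsf B$, extended by zero in the other components. Put $r:=r_J$, $\chi:=\chi_r$ and $g^\eps:=\chi(\Xi^\eps_{\le J}+p-v)$. By Borel--Cantelli, almost surely $\|\Xi^0_k\|_{X_k}\le k\nu_k$ for large $k$. By \eqref{scal} we get, with a random constant,
\[
[\Xi^0_{\le J}+p]_J+|(\Xi^0_{\le J}+p)_\circ(x_0)-v|\lesssim J^2\nu_J .
\]
We may thus fix a large random $J$ such that $\mathcal G_J$ holds and $\|g^0\|_{X_J}\le\mu_J/2$. Then also $\|g^\eps\|_{X_J}\le\mu_J$ and \eqref{good} hold, except on an event of vanishing probability.

We look for $\phi=v+g^\eps+\psi$, where $\psi$ has no driving components and solves
\begin{equation}\label{locfp}
\psi=G_{\ge J}*F[\phi]+W^\eps_J[\phi]+\chi\,G_{<J}*\big(\chi(F[\phi]+H^\eps_J[\phi])\big).
\end{equation}
On the ball $\|\psi\|_{X_J}<\kappa_J/4$ we have $\phi\in\cD_J$. Since $\|F[v]\|_{Z_J}\lesssim r_J^\theta$, Lemma \ref{lemDF} gives
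\[
\|F[\phi]\|_{Z_J}\le(C_*a_*+o(1))\kappa_J .
\]
By \eqref{G2}, the map $\chi G_{<J}*(\chi\,\cdot)$ has norm at most $C_*$ from $Y_J$ to $X_J$. With \eqref{G1}, the r.~h.~s.~of \eqref{locfp} is therefore at most $\kappa_J/32$ in $X_J$, if $a_*$ is small and $J$ is large. It is holomorphic in $\psi$, hence a contraction with constant $\frac14$ on the ball of radius $\kappa_J/8$. Its fixed point is real. By \eqref{conv}, the resulting $\phi^\eps$ converge in probability to $\phi^0$.

By \eqref{c1}, \eqref{c2} and \eqref{locfp}, $u^\eps=T_J^\eps[\phi^\eps]$ satisfies
\[
u^\eps=G_{\ge J}*F^\eps[u^\eps]+\Xi^\eps_{>J}+v+g^\eps+\chi\,G_{<J}*(\chi F^\eps[u^\eps]).
\]
The kernel $G_{\ge J}$ is supported in $B(0,r)$, and $\chi=1$ on $B(x_0,2r)$. So on $B(x_0,r)$ this is \eqref{eqloc}, which proves \textit{i)} and the corresponding part of \textit{iii)}.

\subsection{Periodic solutions}
\mbox{}

Since $[\bar u]_J\lesssim r_J^\theta$, we may fix a deterministic $J$ with $\bar u\in\cD_J$. From now on constants may depend on $J$ and $\bar u$. Consider
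\[
R:=\|\Xi^0_{\le J}\|_{X_J}+\sup_{k\ge J}\Big(\frac{|H^0_k|_k+|W^0_k|_k}{\mu_k}+\frac{\|\Xi_k^0\|_{X_k}}{\nu_k}\Big).
\]
By \eqref{f1}, \eqref{Xi} and Markov's inequality, $R=O(\lambda)$, meaning that $R/\lambda$ is bounded in probability. For small $\lambda$ let $\Omega_\lambda:=\{R\le\lambda^{1/2}\}$, and let $\Omega_\lambda$ be empty otherwise. Then $\Omega_\lambda\subset\mathcal G_J$ and $\mathbb P(\Omega_\lambda)\to1$. We solve
\begin{equation}\label{globfp}
\phi=G*F[\phi]+f+\big\{G_{<J}*H^\eps_J[\phi]+W^\eps_J[\phi]+\Xi^\eps_{\le J}\big\}.
\end{equation}
The curly bracket is a holomorphic map from $\cD_J$ to $X_J$. For $\eps=0$ it is $\lesssim R$, and by \eqref{conv} it converges uniformly, in probability, as $\eps\downarrow0$. By the Cauchy estimate its derivative near $\bar u$ is small as well. Since $\bar u$ is non-degenerate, the implicit function theorem gives a real solution $\phi^\eps$ near $\bar u$, with $\phi^\eps\to\phi^0$ in probability and
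\begin{equation}\label{close}
\|\phi^0-\bar u\|_{X_J}\lesssim R .
\end{equation}
By \eqref{c1} and \eqref{c2}, equation \eqref{globfp} turns into \eqref{eqglob} for $u^\eps=T_J^\eps[\phi^\eps]$. This proves \textit{ii)} and completes \textit{iii)}.

\subsection{The limit is not degenerate}
\mbox{}

We now prove \textit{iv)}, dropping the superscript $\eps=0$. Let
\[
\mathsf F:=F[\phi]+H_J[\phi],\qquad y:=\sum_{k>J}(W_k[\phi]+\Xi_k).
\]
The limit of \eqref{eqglob} reads $u-\bar u=G*(\mathsf F-F[\bar u])+\lambda\Xi$. So we have to show that $\mathsf F-F[\bar u]-DF[\bar u](u-\bar u)=O(\lambda^2)$. By \eqref{H}, this expression equals
\begin{align*}
&\big(F[\phi]-F[\bar u]-DF[\bar u](\phi-\bar u)\big)+S_J[\phi]\\
&\quad+\sum_{k>J}(DF[\phi]-DF[\bar u])(W_k[\phi]+\Xi_k)-DF[\bar u](u-\phi-y).
\end{align*}
The first term is $O(\lambda^2)$ by \eqref{close}, and the second by \eqref{f4}. For the third, the map
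\[
\cD_J\ni\phi'\mapsto\sum_{k>J}DF[\phi'](W_k[\phi]+\Xi_k)\in Y_J
\]
is holomorphic, and is $O(\lambda)$ as in Step 1 of the proof of Proposition \ref{propfix}. So the Cauchy estimate and \eqref{close} apply. For the last term, \eqref{series} gives
\[
u-\phi-y=\sum_{k>J}\big(W_k[\phi_{k-1}]-W_k[\phi]\big).
\]
Both $\phi$ and $\phi_{k-1}$ lie in $\cD_{k-1}$, and $\|\phi_{k-1}-\phi\|_{X_k}\lesssim R$ by \eqref{scal}. Hence the $k$-th summand is $\lesssim R^2\mu_k/\kappa_k$ in $\dot X_k$, and the series is $O(\lambda^2)$ as a distribution. Since $DF[\bar u]$ has smooth coefficients, this concludes the proof of Theorem \ref{main}. \qed

\begin{remark}\rm
Suppose that $G$, $F$, $K$ and $\eta$ are invariant under reflection of the spatial variables. Choosing all auxiliary kernels and cut-offs invariant too, $\mathcal M^\eps$ commutes with the reflection, and its fixed point is invariant. Then the monomials that are odd under the reflection do not appear in \eqref{h}. For \eqref{gkpz}, this leaves a single function $h^\eps(u)$, as in the subcritical theory \cite{OSSW,LOTT}.
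\end{remark}

\appendix

\section{}

We record the moment bound that was used in Lemma \ref{lemloc}.

\begin{lemma}\label{lemMZ}
Let $Z$ be a stationary and centered random field such that $Z(x)$ depends only on $\zeta$ in $B(x,6r_k)$. Then for $j_0\le l\le k$ and $q\ge2$,
\[
\|\varrho_l*Z(x)\|_{L^q(\Omega)}\lesssim\sqrt q\,(r_k/r_l)^{D/2}\|Z(0)\|_{L^q(\Omega)}.
\]
\end{lemma}

\begin{proof}
Symmetrization and the inequalities of Khintchine and Minkowski give
\[
\Big\|\sum_aX_a\Big\|_{L^q}\le C\sqrt q\,\Big(\sum_a\|X_a\|_{L^q}^2\Big)^{1/2}
\]
for independent centered random variables $X_a$. We tile $B(x,r_l)$ by $\lesssim(r_l/r_k)^D$ boxes of size $r_k$. Each contributes to $\varrho_l*Z(x)$ a centered random variable of norm $\lesssim(r_k/r_l)^D\|Z(0)\|_{L^q}$. The boxes fall into a bounded number of families within which their mutual distances exceed $12r_k$. Within a family the contributions are independent, and we apply the inequality above.
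\end{proof}

\end{document}
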